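\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}
\usepackage{hyperref}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\calZ}{\mathcal{Z}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\olH}{\overline{H}}
\newcommand{\eps}{\epsilon}
\newcommand{\norm}[1]{\left\Vert #1\right\Vert}
\newcommand{\jb}[1]{\langle #1\rangle}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\allowdisplaybreaks[4]

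\title[Calder\'on's Problem for H\"older and Barron Conductivities]{On the Uniqueness in Calder\'on's Problem for H\"older and Barron Conductivities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Calder\'on's problem asks whether the conductivity of a body is determined by electrical measurements on its boundary. In dimension three and higher, the known general uniqueness theorems require at least one derivative of the conductivity. This paper goes below that threshold. We prove that on every bounded Lipschitz domain in $\bR^3$, the Dirichlet-to-Neumann map determines a positive scalar conductivity of H\"older class $C^s$ whenever $s>11/12$. No smallness or structural condition is imposed. In every dimension $d\geq 3$, we also prove uniqueness for conductivities that agree outside the domain and whose logarithms lie in the spectral Barron space of order $s>1-1/(2d+6)$. Both classes contain nowhere differentiable functions. The proofs analyze a preconditioned iteration that constructs complex geometrical optics solutions directly from the equation in divergence form.
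\end{abstract}

\maketitle

\section{Introduction}

Electrical impedance tomography seeks the conductivity inside a body from voltages and currents measured on its surface. Its mathematical model, posed by Calder\'on \cite{Cal}, has guided much of the theory of inverse problems for partial differential equations. A voltage $f$ on the boundary of a domain $\Omega\subset\bR^d$ with conductivity $\gamma$ induces a potential $u$ solving
\begin{equation}\label{PDE}
    \nabla\cdot(\gamma\nabla u)=0\ \text{ in }\Omega,\qquad u=f\ \text{ on }\partial\Omega .
\end{equation}
The measurements are encoded in the Dirichlet-to-Neumann map $\Lambda_\gamma:f\mapsto\gamma\partial_\nu u$. Calder\'on asked whether $\Lambda_\gamma$ determines $\gamma$.

In the plane the answer is positive for all measurable conductivities that are bounded above and below \cite{AP}. For $d\geq3$ it is positive for smooth conductivities \cite{SU}, and a long line of work lowered the required regularity to one derivative: Lipschitz continuity suffices \cite{HT,Hab,CR}, and so does $W^{1,d}$ when $d=3,4$ \cite{Hab}. There were reasons to regard one derivative as a barrier. The proofs pass through the potential $\Delta\sqrt\gamma/\sqrt\gamma$, and their estimates need $\nabla\gamma\in L^2$. Unique continuation fails for anisotropic operators whose coefficients are H\"older continuous of every order below one \cite{Plis,Man}. Lipschitz continuity was even conjectured to be the optimal assumption; see \cite{Uhl} and the introduction of \cite{HT}. To our knowledge, the following question has remained open.

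\smallskip
{\em In dimension $d\geq 3$, does the Dirichlet-to-Neumann map determine a conductivity that is only known to be H\"older continuous of some order $s<1$?}
\smallskip

\paragraph{\textbf{Our contributions}} We answer this question affirmatively in the physical dimension $d=3$. In higher dimensions we obtain uniqueness below one derivative in the scale of spectral Barron spaces. Precise statements are in Section~\ref{sec:mainthm}.

\smallskip
\paragraph{\textbf{Main Theorem (informal version)}} In dimension three, two positive conductivities in $C^s(\overline\Omega)$, $s>11/12$, with the same boundary measurements are equal. In any dimension $d\geq3$, the same holds for conductivities that agree outside $\Omega$ and have more than $1-1/(2d+6)$ derivatives in the Barron sense.
\smallskip

Our starting point is the method of Chen, Lu and Lu \cite{CLL} for the forward problem. They precondition an elliptic equation by the inverse of a constant-coefficient operator. The resulting iteration contracts in $H^1$ at a rate that depends only on the size of the coefficients. For the cosine activation they then follow the iterates one plane wave at a time, so that the preconditioner cancels the derivatives and only the Barron norms of the coefficients are paid for. We carry this out for solutions that grow like $e^{\zeta\cdot x}$, where $\zeta\in\bC^d$ has size $T$. The plane-wave estimate shows that the iteration contracts for most $\zeta$ when the conductivity is a Barron function. In dimension three, a Hilbert--Schmidt estimate gives the same conclusion for every conductivity in $C^s$.

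Contraction alone does not give uniqueness. The boundary data determine a scattering transform whose first iterate is the Fourier transform of $\frac12\Delta\log\gamma$. The second iterate, however, can be as large as $T^{2-2s}$, so the usual limit $T\to\infty$ is unavailable. We average the second iterate exactly over a complex line of vectors $\zeta$, and use the result at frequencies up to a small power of $T$. This shows that $\log(\gamma_1/\gamma_2)$ has more than $2-s$ derivatives, although each conductivity is only assumed to have $s$. The divergent parts of the two second iterates then cancel, and the limit can be taken in their difference.

\smallskip
\paragraph{\textbf{Related works}} Complex geometrical optics solutions, and their construction by a Neumann series, are due in this context to Sylvester and Uhlmann \cite{SU}. That the scattering transform is determined by $\Lambda_\gamma$ goes back to Nachman \cite{Nac} and Novikov \cite{Nov}. Conductivities with about $3/2$ derivatives were treated in \cite{Br96,PPU,BT}, and we borrow from \cite{PPU} the idea of smoothing the conductivity at a scale tied to $\zeta$. Discontinuous conductivities can be recovered under structural hypotheses such as piecewise analyticity \cite{KV}. For $d\geq5$, the Sobolev results of \cite{Hab} were improved in \cite{HKL,PV}, always with at least one derivative. Our gain of regularity is in the spirit of the recovery of singularities from the Born approximation \cite{PS}. Barron spaces originate in neural network approximation \cite{Barron}; see \cite{CLL,CHYZ} for their role in the forward theory of elliptic equations.

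The closest works are those of Haberman and Tataru \cite{HT} and Haberman \cite{Hab}. From them we take the weighted norms, the localization estimate, and the idea of averaging both the source and the operator norm over $\zeta$. Our argument differs in three respects: (1) it never forms $\Delta\sqrt\gamma/\sqrt\gamma$, which need not be a distribution here; (2) it uses a power saving in the averaged operator norm, which compensates for the missing fraction of a derivative; (3) it allows the error term in the Born approximation to diverge, and removes it by comparing the two conductivities.

\smallskip
\paragraph{\textbf{Organization}} Section~\ref{sec:main-result} fixes the setting and states the theorems. Section~\ref{sec:proof} introduces the iteration, states the estimates that we need, and derives the theorems from them. Section~\ref{sec:conclude} lists remaining questions. The estimates are proved in the appendices.

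\section{Problem setup and main results}\label{sec:main-result}

\subsection{Problem description}

\paragraph{\textbf{Notations}} We write $\hat f(\eta)=\calF f(\eta)=\int e^{-ix\cdot\eta}f(x)\,dx$ and $\jb{\eta}=(1+|\eta|^2)^{1/2}$. The dot product on $\bC^d$ and the pairing $\jb{\cdot,\cdot}$ are bilinear. A Fourier multiplier is denoted by its symbol. The symbol $\norm{\cdot}$ stands for the norm of $L^2(\bR^d)$ or the operator norm on that space, and $B_R$ is the open ball of radius $R$ about the origin. Constants implied by $\lesssim$ may depend on $d$, $s$, the conductivities, and an arbitrarily small number $\eps>0$ when it appears. They never depend on the large parameters $T$ and $\lambda$.

Let $\Omega\subset\bR^d$ be a bounded Lipschitz domain, and let $\gamma$ be a positive continuous function on $\overline\Omega$. For $f\in H^{1/2}(\partial\Omega)$, problem \eqref{PDE} has a unique solution $u\in H^1(\Omega)$. The Dirichlet-to-Neumann map is defined by
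\[
    \jb{\Lambda_\gamma f,v|_{\partial\Omega}}=\int_\Omega\gamma\nabla u\cdot\nabla v\,dx,\qquad v\in H^1(\Omega).
\]

\subsection{Barron spaces}

For $0<s<1$, let $C^s$ be the space of bounded functions that are uniformly H\"older continuous of order $s$. We also use a smaller space, whose elements are absolutely convergent superpositions of plane waves.

\begin{definition}
For $r\in\bR$, the spectral Barron space $\calB^r$ consists of the tempered distributions $f$ on $\bR^d$ such that $\hat f$ is a function and
\[
    \norm{f}_{\calB^r}:=\int_{\bR^d}\jb{\eta}^r|\hat f(\eta)|\,d\eta<\infty .
\]
\end{definition}

\begin{proposition}\label{prop:Barron}
Let $0<s<1$. Then $\calB^s\subset C^s(\bR^d)$ and $\norm{fg}_{\calB^s}\lesssim\norm{f}_{\calB^s}\norm{g}_{\calB^s}$. Moreover, $\calB^s$ contains real functions that are not in $W^{1,1}$ on any open subset of $\Omega$.
\end{proposition}

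The proof is in Appendix~\ref{app:reduction}. The last assertion shows that neither class considered below is covered by the theorems that assume one derivative.

\subsection{Main theorems}\label{sec:mainthm}

\begin{theorem}\label{thm:holder}
Let $\Omega\subset\bR^3$ be a bounded Lipschitz domain and let $11/12<s<1$. If $\gamma_1,\gamma_2\in C^s(\overline\Omega)$ are positive and $\Lambda_{\gamma_1}=\Lambda_{\gamma_2}$, then $\gamma_1=\gamma_2$.
\end{theorem}

For general $d\geq 3$ we set
\[
    s_d:=1-\frac1{2d+6},\qquad\text{so that}\qquad s_3=\frac{11}{12}.
\]

\begin{theorem}\label{thm:barron}
Let $d\geq3$, let $\Omega\subset\bR^d$ be a bounded Lipschitz domain, and let $s_d<s<1$. Suppose that $\gamma_1,\gamma_2$ are positive functions on $\bR^d$ that agree outside $\Omega$ and satisfy $\log\gamma_1,\log\gamma_2\in\calB^s$. If $\Lambda_{\gamma_1}=\Lambda_{\gamma_2}$, then $\gamma_1=\gamma_2$.
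\end{theorem}

We prove the two theorems together. As shown in Appendix~\ref{app:reduction}, both reduce to the following situation, which is assumed from now on.

\begin{assumption}\label{asp}
We have $d\geq3$, $s_d<s<1$ and $\Omega\subset B_{1/2}$. The conductivities are $\gamma_j=e^{2\phi_j}$, where $\phi_1,\phi_2\in C^s(\bR^d)$ are real, are supported in $B_{1/2}$, and agree outside $\Omega$. Their Dirichlet-to-Neumann maps on $\Omega$ coincide. Finally, one of the following holds:
\[
    \textup{(H)}\quad d=3;\qquad\qquad\textup{(B)}\quad\phi_1,\phi_2\in\calB^s .
\]
\end{assumption}

We put $w=\phi_1-\phi_2$ and $\Phi=\phi_1+\phi_2$. The goal is to show that $w=0$.

\section{Proofs of the main results}\label{sec:proof}

\subsection{Preconditioned functional iterative scheme}\label{sec:scheme}

The iteration of \cite{CLL} is $u_{n+1}=u_n-\alpha(I-\Delta)^{-1}(\calL u_n-f)$. Since we look for exponentially growing solutions, we precondition with the inverse of a conjugated Laplacian instead. Let $T$ be large, and let
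\[
    \calV_T=\{\zeta=\rho+i\xi\in\bC^d:\ \zeta\cdot\zeta=0,\ T\leq|\rho|\leq2T\}.
\]
For $\zeta\in\calV_T$, the operator $-e^{-\zeta\cdot x}\Delta e^{\zeta\cdot x}$ has the symbol $p_\zeta(\eta)=|\eta|^2-2i\zeta\cdot\eta$. Its zero set
\[
    \Sigma_\zeta=\{\eta\in\bR^d:\ \eta\cdot\rho=0,\ |\eta+\xi|=|\rho|\}
\]
is a sphere of codimension two through the origin. We define
\[
    \delta_\zeta(\eta)=\operatorname{dist}(\eta,\Sigma_\zeta),\qquad W_\zeta(\eta)=1+\frac{T}{1+\delta_\zeta(\eta)},\qquad G_\zeta F=\calF^{-1}(\hat F/p_\zeta).
\]
As $1/p_\zeta$ is locally integrable, $G_\zeta$ maps compactly supported elements of $H^{-1}$ into $H^1_{\rm loc}$.

Let $\gamma=e^{2\phi}$, with $\phi\in C^s$ real and supported in $B_{1/2}$. Let $g\in C_c^\infty(B_1)$ be real; we call $g$ a \emph{gauge}. Write $h=e^{2(\phi-g)}-1$ and $Dv=(v,T^{-1}\nabla v)$. Expanding the product and integrating the term $\nabla g\cdot\nabla(vv')$ by parts gives, for $v\in H^1_{\rm loc}$ and $v'\in C_c^\infty$,
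\[
    \int\gamma\nabla(e^{-g}v)\cdot\nabla(e^{-g}v')=\int\nabla v\cdot\nabla v'+T^2\int Dv'\cdot A\,Dv,
\]
where $A$ is the symmetric matrix field, supported in $B_1$, given by
\begin{equation}\label{eq:A}
    A=\begin{pmatrix}T^{-2}\bigl(\Delta g+(1+h)|\nabla g|^2\bigr)&-T^{-1}h\,\nabla g^{\top}\\ -T^{-1}h\,\nabla g&h\,I\end{pmatrix}.
\end{equation}
Put
\[
    D_\zeta\psi=\bigl(\psi,T^{-1}(\nabla+\zeta)\psi\bigr),\qquad D_\zeta^\dagger(Y^0,\mathbf Y)=Y^0-T^{-1}(\nabla+\zeta)\cdot\mathbf Y,\qquad\be_\zeta=(1,\zeta/T).
\]
Then $u=e^{\zeta\cdot x-g}\psi$ solves $\nabla\cdot(\gamma\nabla u)=0$ in $\bR^d$ if and only if
\[
    \calL_\zeta\psi:=p_\zeta\psi+T^2D_\zeta^\dagger AD_\zeta\psi=0 .
\]
Our iteration starts from $\psi_0=1$ and reads
\begin{equation}\label{eq:iteration}
    \psi_{n+1}=\psi_n-G_\zeta\calL_\zeta\psi_n=1-T^2G_\zeta D_\zeta^\dagger AD_\zeta\psi_n .
\end{equation}
The preconditioner absorbs both derivatives, up to the weight $W_\zeta$.

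\begin{lemma}\label{lem:precond}
There is a matrix-valued Fourier multiplier $\calG_\zeta$ with $|\calG_\zeta(\eta)|\leq C_0W_\zeta(\eta)$, where $C_0$ depends only on $d$, such that $\calG_\zeta Y=T^2D_\zeta G_\zeta D_\zeta^\dagger Y$ on $B_1$ for every $Y\in L^2$ supported in $B_1$.
\end{lemma}

In terms of $Y_n=AD_\zeta\psi_n$, the iteration \eqref{eq:iteration} becomes $Y_{n+1}=A\be_\zeta-A\calG_\zeta Y_n$. We call $\zeta$ \emph{admissible} for $A$ if
\[
    C_0\,\bigl\Vert W_\zeta^{1/2}AW_\zeta^{1/2}\bigr\Vert\leq\tfrac12 .
\]
In that case the iteration contracts by the factor $1/2$ in the norm $\Vert W_\zeta^{1/2}Y\Vert$. It therefore converges to the unique solution $Y\in L^2$ of
\begin{equation}\label{eq:fixed}
    Y=A\be_\zeta-A\calG_\zeta Y .
\end{equation}
For $k\in\Sigma_\zeta$, the vector $\zeta'=-\zeta-ik$ again belongs to $\calV_T$, and we define the \emph{scattering transform}
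\begin{equation}\label{eq:S}
    S_\zeta(k)=T^2\calF(D_\zeta^\dagger Y)(k)=T^2\,\be_{\zeta'}\cdot\hat Y(k).
\end{equation}

\begin{lemma}\label{lem:invariance}
Consider two conductivities of the above form that agree outside $\Omega$ and have the same Dirichlet-to-Neumann map on $\Omega$. Equip each with an arbitrary gauge. If $\zeta$ is admissible for both matrix fields, then the two scattering transforms agree on $\Sigma_\zeta$.
\end{lemma}

From now on, unless stated otherwise, $\phi$ is $\phi_1$ or $\phi_2$ and the gauge is $g=\varrho_T*\phi$. Here $\varrho_T=T^d\varrho(T\,\cdot)$, and $\varrho\in C_c^\infty(B_1)$ is real and even with integral one. Then $\norm{\phi-g}_{L^\infty}\lesssim T^{-s}$ and $\norm{\nabla^jg}_{L^\infty}\lesssim T^{j-s}$ for $j=1,2$. Write $A=A^{(1)}+A^{(2)}+A^{(3)}$, where $A^{(1)}$ and $A^{(2)}$ are the parts of \eqref{eq:A} that are homogeneous of degree one and two in $\phi$. Thus $A^{(1)}=\operatorname{diag}\bigl(T^{-2}\Delta g,\,2(\phi-g)I\bigr)$, and
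\begin{equation}\label{eq:A-bounds}
    \Vert A^{(j)}\Vert_{L^\infty}\lesssim T^{-js}\quad(j=1,2,3),\qquad |\calF A^{(1)}(\eta)|\lesssim\min\{1,|\eta|/T\}^2\,|\hat\phi(\eta)| .
\end{equation}

These bounds only give $\Vert W_\zeta^{1/2}AW_\zeta^{1/2}\Vert\lesssim T^{1-s}$. To do better, we choose $\zeta$ at random. Let $O=(e_1,\dots,e_d)$ be a Haar-distributed orthonormal basis. Let $z\in\bC$ be independent of $O$, with density $T^{-2}\beta(|z|/T)$ for a fixed smooth $\beta$ supported in $[1,2]$. We set
\[
    \zeta=z(e_1+ie_2)\in\calV_T,
\]
and write $\eta_\perp$ for the projection of $\eta$ onto the span of $e_1,e_2$. A subscript on $\bE$ or $\bP$ indicates that only the named variable is integrated.

\begin{proposition}\label{prop:contract}
The probability that $\zeta$ is not admissible for $A$ is $\lesssim T^{3-4s+\eps}$.
\end{proposition}

The three statements of this subsection are proved in Appendix~\ref{app:scheme}.

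\subsection{The second iterate and recovery of the conductivity}\label{sec:second}

For $k\in\bR^d$, define
\begin{equation}\label{eq:H}
    H_\zeta[\phi](k)=-|k|^2\calF\bigl(\phi+\tfrac12\phi^2\bigr)(k)-\frac1{(2\pi)^d}\int|k-\eta|^2\hat\phi(k-\eta)\hat\phi(\eta)\,m_\zeta(\eta)\,d\eta,
\end{equation}
where $m_\zeta(\eta)=2i\zeta\cdot\eta/p_\zeta(\eta)=|\eta|^2/p_\zeta(\eta)-1$. The integral converges absolutely because $\phi\in H^{1/2}$ has compact support. The function $H_\zeta[\phi]$ is the expansion of $S_\zeta$ to second order in $\phi$.

\begin{lemma}\label{lem:expansion}
Let $a(\zeta)=T^{-s}+\Vert W_\zeta A^{(1)}\be_\zeta\Vert$. Then $\bE\,a(\zeta)^2\lesssim T^{-2s+\eps}$. If $\zeta$ is admissible and $k\in\Sigma_\zeta$, then
\[
    |S_\zeta(k)-H_\zeta[\phi](k)|\lesssim T^{3-2s}\,a(\zeta)\,a(\zeta').
\]
\end{lemma}

The multiplier $m_\zeta$ is singular on $\Sigma_\zeta$, but its average in $z$ is bounded. Indeed, $p_\zeta(\eta)=|\eta|^2+bz$ with $|b|=2|\eta_\perp|$. The mean of $|\eta|^2/(|\eta|^2+bz)$ over a circle $|z|=r$ is $1$ if $r|b|<|\eta|^2$ and $0$ if $r|b|>|\eta|^2$. Hence $\bE_z\,m_\zeta=\chi_O-1$, where
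\[
    \chi_O(\eta)=\bP_z\bigl(2|z||\eta_\perp|<|\eta|^2\bigr).
\]
Consequently $\olH_O[\phi]:=\bE_zH_\zeta[\phi]$ is given by
\begin{equation}\label{eq:Hbar}
    \olH_O[\phi](k)=-|k|^2\calF\bigl(\phi+\tfrac12\phi^2\bigr)(k)+\frac1{(2\pi)^d}\int|k-\eta|^2\hat\phi(k-\eta)\hat\phi(\eta)\bigl(1-\chi_O(\eta)\bigr)d\eta .
\end{equation}
The next proposition is the only consequence of $\Lambda_{\gamma_1}=\Lambda_{\gamma_2}$ that we use in the final argument.

\begin{proposition}\label{prop:comparison}
If $1\leq\lambda\leq T^{1/5}$ and $0<t\leq\lambda$, then
\[
    \bE_O\bigl|\olH_O[\phi_1](te_3)-\olH_O[\phi_2](te_3)\bigr|^2\lesssim T^{3-4s+\eps}\bigl(\lambda^{2-s}+T^{2-2s}\bigr)^2 .
\]
\end{proposition}

For a function $F$ of $(O,t)$, write
\[
    [F]_\lambda=\Bigl(\int_0^\lambda\bE_O|F(O,t)|^2\,t^{d-1}dt\Bigr)^{1/2}.
\]
If $F(O,t)=f(te_3)$, this is a fixed multiple of $\norm{f}_{L^2(B_\lambda)}$.

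\begin{lemma}\label{lem:quadratic}
Let $\lambda$ be a large power of two and let $T=\lambda^{d+2}$. For $0<t\leq\lambda$ we can write
\[
    \olH_O[\phi](te_3)=\widehat{\Delta\phi}(te_3)+J(O,t)+J'(O,t),\qquad|J|\lesssim T^{2-2s},\qquad[J']_\lambda\lesssim1 .
\]
If $d=3$, then also $[J]_\lambda\lesssim T^{2-2s}$.
\end{lemma}

These three statements are proved in Appendix~\ref{app:second}. We now deduce the main theorems.

\begin{proof}[Proof of Theorems~\ref{thm:holder} and~\ref{thm:barron}]
\emph{Step 1: the difference $w$ has more than $2-s$ derivatives.} Take $T=\lambda^{d+2}$. Since $s>s_d$, we have $(2d+4)(1-s)<s$. In particular $T^{2-2s}\leq\lambda^{2-s}$, and Proposition~\ref{prop:comparison} gives
\[
    \bigl[\olH_O[\phi_1](te_3)-\olH_O[\phi_2](te_3)\bigr]_\lambda^2\lesssim\lambda^{d+4-2s}\,T^{3-4s+\eps}=\lambda^{2s-(4d+12)(s-s_d)+(d+2)\eps}.
\]
Choose $\eps$ and $\kappa\in(0,1/4)$ so small that the right side is at most $\lambda^{2s-4\kappa}$ and $T^{2-2s}\leq\lambda^{s-2\kappa}$. By Lemma~\ref{lem:quadratic}, the function $\widehat{\Delta w}(te_3)$ is the sum of a function bounded by $C\lambda^{s-2\kappa}$ and a function $F$ with $[F]_\lambda\lesssim\lambda^{s-2\kappa}$. Hence
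\[
    \Vert\widehat{\Delta w}\Vert_{L^2(B)}\lesssim\lambda^{s-2\kappa}\quad\text{for every unit ball }B\subset B_\lambda .
\]
If $\theta\in C_c^\infty$ equals one on $B_1$, then $\hat w=(2\pi)^{-d}\hat\theta*\hat w$. Since $\lambda$ is an arbitrary large power of two, it follows that $|\hat w(\eta)|\lesssim\jb{\eta}^{s-2-2\kappa}$. When $d=3$, the last assertion of Lemma~\ref{lem:quadratic} gives the stronger bound $\Vert\widehat{\Delta w}\Vert_{L^2(B_\lambda)}\lesssim\lambda^{s-2\kappa}$, and therefore $w\in H^{2-s+\kappa}$.

To treat the two cases together, let $\sigma=1-s+\kappa<1/2$ and define
\[
    (\calZ,\calZ')=(H^\sigma,H^{-\sigma})\ \text{ in case (H)},\qquad(\calZ,\calZ')=\bigl(\{f:\jb{\eta}^\sigma\hat f\in L^\infty\},\,\calB^{-\sigma}\bigr)\ \text{ in case (B)}.
\]
Plancherel's formula defines a bounded pairing between $\calZ'$ and $\calZ$. We have shown that $\nabla w\in\calZ$. Also $\nabla\Phi\in\calZ'$, because $1-\sigma<s$.

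\smallskip
\emph{Step 2: an equation for $w$.} By Step 1 and the inequality $\jb{\eta+\eta'}\leq\sqrt2\jb{\eta}\jb{\eta'}$,
\begin{equation}\label{eq:dominated}
    \int\bigl(\jb{\eta}^2+\jb{k-\eta}^2\bigr)|\hat w(\eta)|\,|\hat\Phi(k-\eta)|\,d\eta\lesssim\jb{k}^{2}.
\end{equation}
We have $\phi_1^2-\phi_2^2=w\Phi$ and
\[
    \hat\phi_1(k-\eta)\hat\phi_1(\eta)-\hat\phi_2(k-\eta)\hat\phi_2(\eta)=\tfrac12\bigl(\hat w(k-\eta)\hat\Phi(\eta)+\hat\Phi(k-\eta)\hat w(\eta)\bigr).
\]
Fix $O$ and $k$, and let $T\to\infty$. Then $\chi_O(\eta)\to0$ whenever $\eta_\perp\neq0$. By \eqref{eq:Hbar}, \eqref{eq:dominated} and dominated convergence, $\olH_O[\phi_1](k)-\olH_O[\phi_2](k)$ tends to
\begin{align*}
    I(k)&=-|k|^2\hat w(k)+\frac1{(2\pi)^d}\int\frac{|\eta|^2+|k-\eta|^2-|k|^2}{2}\,\hat w(\eta)\hat\Phi(k-\eta)\,d\eta\\
    &=-|k|^2\hat w(k)-\frac1{(2\pi)^d}\int\eta\cdot(k-\eta)\,\hat w(\eta)\hat\Phi(k-\eta)\,d\eta .
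\end{align*}
On the other hand, for fixed $\lambda$ the bound in Proposition~\ref{prop:comparison} is $O(T^{7-8s+\eps})$, which tends to zero. By Fatou's lemma, $I=0$ almost everywhere. This is the Fourier transform of the equation $\Delta w+\nabla\Phi\cdot\nabla w=0$. Precisely, by \eqref{eq:dominated} and Fubini's theorem,
\begin{equation}\label{eq:weak}
    \jb{\Delta w,\varphi}+\jb{\nabla\Phi,\varphi\nabla w}=0\qquad\text{for all }\varphi\in C_c^\infty(\bR^d).
\end{equation}

\smallskip
\emph{Step 3: $w$ vanishes.} Let $v\in C_c^\infty$ and $\Phi_n=\varrho_n*\Phi$. Taking $\varphi=e^{\Phi_n}v$ in \eqref{eq:weak} yields
\[
    \jb{\nabla w,e^{\Phi_n}\nabla v}=\jb{\nabla(\Phi-\Phi_n),\,e^{\Phi_n}v\nabla w}.
\]
The functions $e^{\Phi_n}v$ are bounded in $C^s$, and in case (B) they are bounded in $\calB^s$ by Proposition~\ref{prop:Barron}. As $0<\sigma<s$, multiplication by them is uniformly bounded on $\calZ$. Since $\nabla\Phi_n\to\nabla\Phi$ in $\calZ'$, the right side tends to zero.

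Recall that on functions with a fixed compact support, $C^{s'}$ embeds in $H^{1/2}$ for $s'>1/2$. Thus $\nabla w\in H^{-1/2}$ and $e^{\Phi_n}\nabla v\to e^\Phi\nabla v$ in $H^{1/2}$, so that
\begin{equation}\label{eq:veryweak}
    \jb{\nabla w,e^\Phi\nabla v}=0 .
\end{equation}
By mollification and the same embedding, \eqref{eq:veryweak} extends to compactly supported $v\in C^{1,s}$.

By Schauder theory \cite[Theorem 8.34]{GT}, the equation $\nabla\cdot(e^\Phi\nabla v)=w$ in $B_2$, with zero boundary values, has a weak solution in $C^{1,s}(\overline{B_2})$. Multiply it by a cutoff that is supported in $B_2$ and equals one on $B_1$. Testing the equation with $\varrho_n*w$ and letting $n\to\infty$ gives $\jb{\nabla w,e^\Phi\nabla v}=-\int w^2$. Together with \eqref{eq:veryweak}, this shows that $w=0$.
\end{proof}

\section{Conclusion}\label{sec:conclude}

We have shown that Lipschitz continuity is not the H\"older threshold for uniqueness in Calder\'on's problem in dimension three. We have also shown that, in the Barron scale, uniqueness holds below one derivative in every dimension $d\geq3$.

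We do not claim that the exponents are optimal. The contraction estimate is already effective for $s>3/4$, and the restriction $s>s_d$ comes from the way we discard the exceptional vectors $\zeta$. We do not prove the H\"older theorem for $d\geq4$, where the Hilbert--Schmidt estimate no longer gains a power of $T$. Our arguments say nothing about conductivities that are merely continuous or bounded. It would also be of interest to derive stability estimates and a reconstruction procedure in the classes considered here.

\appendix

\section{Proofs for Section~\ref{sec:main-result}}\label{app:reduction}

\begin{proof}[Proof of Proposition~\ref{prop:Barron}]
The embedding follows from $|e^{iy\cdot\eta}-1|\leq2|y|^s|\eta|^s$, and the product estimate from $\jb{\eta+\eta'}\leq\sqrt2\jb{\eta}\jb{\eta'}$. Let $\theta\in C_c^\infty$ be real and equal to one on $\Omega$. The function $\theta(x)\sum_{j\geq1}j^{-2}2^{-js}\cos(2^jx_1)$ belongs to $\calB^s$. The series is lacunary and the coefficients of its formal derivative are unbounded, so it is nowhere differentiable in $x_1$. Hence it is not absolutely continuous on any interval.
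\end{proof}

\paragraph{\textbf{Reduction to Assumption~\ref{asp}}} In Theorem~\ref{thm:holder} we use boundary determination \cite{Br01}: if two positive continuous conductivities on the closure of a bounded Lipschitz domain have the same Dirichlet-to-Neumann map, then they agree on the boundary. Extend $\phi_1=\frac12\log\gamma_1$ to a compactly supported function in $C^s(\bR^3)$. Let $\phi_2=\frac12\log\gamma_2$ in $\Omega$ and $\phi_2=\phi_1$ outside. Then $\phi_2\in C^s(\bR^3)$, since a segment from $\Omega$ to its complement meets $\partial\Omega$.

In Theorem~\ref{thm:barron}, take $\phi_j=\frac12\theta\log\gamma_j$ with $\theta$ as in the preceding proof. In both cases a dilation gives Assumption~\ref{asp}.

\smallskip
\paragraph{\textbf{Dyadic estimates}} Let $\phi\in C^s$ be supported in $B_{1/2}$. Let $\phi=\sum_N\phi_N$, $N=1,2,4,\dots$, be a Littlewood--Paley decomposition. Thus $\hat\phi_N$ is supported in $\{N/2\leq|\eta|\leq2N\}$, or in $\{|\eta|\leq2\}$ when $N=1$, and $\hat\phi_{\leq N}=\hat\phi$ on $\{|\eta|\leq N\}$. In the appendices a dyadic subscript always has this meaning. Since $\norm{\phi(\cdot+y)-\phi}_{L^q}\lesssim|y|^s$ for $1\leq q\leq\infty$, we have
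\begin{equation}\label{eq:LP}
    \norm{\phi_N}_{L^q}\lesssim N^{-s},\qquad\norm{\nabla^j\phi_{N}}_{L^q}+\norm{\nabla^j\phi_{\leq N}}_{L^q}\lesssim N^{j-s}\quad(j=1,2).
\end{equation}
Let $\phi^*(\eta)=\sup_{|y|\leq1}\bigl(|\hat\phi(\eta+y)|+|\nabla\hat\phi(\eta+y)|\bigr)$. Because $\phi$ has compact support, $\phi^*$ is bounded by the convolution of $|\hat\phi|$ with a rapidly decreasing function. Hence
\begin{equation}\label{eq:Fourier}
    \phi^*(\eta)\lesssim\jb{\eta}^{-s},\qquad\norm{\phi^*}_{L^2(\jb{\eta}\geq N)}\lesssim N^{-s},\qquad\int\min\{1,|\eta|/T\}^2|\hat\phi|^2d\eta\lesssim T^{-2s}.
\end{equation}
The same estimates hold for $\phi^2$.

\section{Proofs for Section~\ref{sec:scheme}}\label{app:scheme}

We drop the subscript $\zeta$ when no confusion can arise. Let $\tau=|\rho|$, and split $\eta+\xi=(y_1,y')$ into its components along and orthogonal to $\rho$. Then
\[
    |p(\eta)|^2=\bigl((|y'|-\tau)^2+y_1^2\bigr)\bigl((|y'|+\tau)^2+y_1^2\bigr).
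\]
The first factor is $\delta(\eta)^2$. Therefore, with constants independent of $\zeta$ and $T$,
\begin{equation}\label{eq:p}
    |p(\eta)|\asymp\delta(\eta)\bigl(T+\delta(\eta)\bigr).
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:precond}]
This is a form of the localization estimate in \cite{HT}. Let $\theta\in C_c^\infty$ equal one on $B_4$, and let $\widetilde G$ be convolution with $\theta\,\calF^{-1}(1/p)$. Then $\widetilde GF=GF$ on $B_2$ whenever $F$ is supported in $\overline{B_1}$. The symbol of $\widetilde G$ is $(2\pi)^{-d}\hat\theta*(1/p)$.

Since $\Sigma$ is a sphere of codimension two and radius at least one, \eqref{eq:p} shows that the integral of $1/|p|$ over the unit ball about $\eta$ is $\lesssim(1+\delta(\eta))^{-1}(T+\delta(\eta))^{-1}$. This majorant changes by at most a factor $(1+|y|)^2$ when $\eta$ is shifted by $y$. As $\hat\theta$ decreases rapidly, the symbol of $\widetilde G$ obeys the same bound. The symbols of $D_\zeta$ and $D_\zeta^\dagger$ are $\lesssim(T+\delta)/T$. Thus the symbol of $\calG=T^2D_\zeta\widetilde GD_\zeta^\dagger$ is $\lesssim(T+\delta)/(1+\delta)\leq W$.
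\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:invariance}]
Denote the conductivities, gauges and matrix fields by $\gamma_j$, $g_j$ and $A_j$. Let $Y_1$ solve \eqref{eq:fixed} for $A_1$, and set $F_1=T^2D_\zeta^\dagger Y_1$ and $\psi_1=1-GF_1$. Then $Y_1=A_1D_\zeta\psi_1$, so $u_1=e^{\zeta\cdot x-g_1}\psi_1$ solves $\nabla\cdot(\gamma_1\nabla u_1)=0$ in $\bR^d$.

Let $u_2=u_1$ outside $\Omega$. Inside $\Omega$, let $u_2$ be the solution for $\gamma_2$ with the same trace as $u_1$. Since the Dirichlet-to-Neumann maps agree, $\nabla\cdot(\gamma_2\nabla u_2)=0$ in $\bR^d$. Put
\[
    \psi_2=e^{-\zeta\cdot x+g_2}u_2,\qquad Y_2=A_2D_\zeta\psi_2,\qquad F_2=T^2D_\zeta^\dagger Y_2 .
\]
The function $r=\psi_2-\psi_1\in H^1$ has compact support and satisfies $p\,\hat r=\hat F_1-\hat F_2$. Hence $r=G(F_1-F_2)$ and $\psi_2=1-GF_2$. It follows that $Y_2$ is the solution of \eqref{eq:fixed} for $A_2$. Finally, $\hat F_1-\hat F_2=p\,\hat r$ vanishes on $\Sigma$.
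\end{proof}

The next lemma records how often a given frequency lies near $\Sigma_\zeta$.

\begin{lemma}\label{lem:prob}
For $\eta\neq0$, $r>0$, $\mu\geq1$ and every basis $O$,
\begin{equation}\label{eq:prob}
    \bP_z\bigl(|p_\zeta(\eta)|\leq r\bigr)\lesssim\frac{r^2}{(|\eta|^2+T|\eta_\perp|)^2},\qquad\bP\bigl(\delta_\zeta(\eta)\leq\mu\bigr)\lesssim\frac{\mu^2\log T}{|\eta|^2}.
\end{equation}
\end{lemma}

\begin{proof}
Write $p=|\eta|^2+bz$, where $|b|=2|\eta_\perp|$ and $|z|\leq2T$. If $|\eta|^2\geq4T|b|$, then $|p|\geq|\eta|^2/2$, which gives the first bound. Otherwise the event confines $z$ to a disk of radius $r/|b|$, and the density of $z$ is $O(T^{-2})$.

The second bound is trivial if $|\eta|\leq1$. It is also trivial if $\mu\geq T$, because $|\eta|\leq\delta(\eta)+4T$. In the remaining case, $\delta\leq\mu$ implies $|p|\lesssim T\mu$. Since $\bP_O(|\eta_\perp|\leq r|\eta|)\lesssim r^2$, the first bound gives
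\[
    \bP(\delta\leq\mu)\lesssim\frac{\mu^2}{|\eta|^2}\,\bE_O\Bigl(\frac1T+\frac{|\eta_\perp|}{|\eta|}\Bigr)^{-2}\lesssim\frac{\mu^2\log T}{|\eta|^2}.\qedhere
\]
\end{proof}

We also use the following symmetry. The law of $\zeta$ is invariant under the orthogonal group, which acts transitively on the null vectors of a given length. Hence any random null vector with an invariant law, whose real part has length $|z|$, has the same law as $\zeta$.

\begin{proof}[Proof of Proposition~\ref{prop:contract}]
By \eqref{eq:A-bounds} and $W\leq1+T$, we have $\Vert W^{1/2}(A-A^{(1)})W^{1/2}\Vert\lesssim T^{1-2s}$, which tends to zero. It therefore suffices to bound the probability that $\Vert W^{1/2}A^{(1)}W^{1/2}\Vert>1/(4C_0)$.

\smallskip
\emph{Case (B).} Let $\omega=\rho/|\rho|$, which is uniformly distributed on the sphere. Since $\delta(\eta)\geq|\omega\cdot\eta|$, one of $\delta(\eta)$ and $\delta(\eta+k)$ is at least $|\omega\cdot k|/2$. For a single plane wave this gives
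\[
    \bigl\Vert W^{1/2}e^{ik\cdot x}W^{1/2}\bigr\Vert^2=\sup_\eta W(\eta)W(\eta+k)\lesssim T\Bigl(1+\frac{T}{1+|\omega\cdot k|}\Bigr).
\]
The expectation of the right side is $\lesssim T(1+T/|k|)\log T$. Write $A^{(1)}$ as a superposition of plane waves. By Minkowski's inequality and \eqref{eq:A-bounds},
\begin{align*}
    \Bigl(\bE\bigl\Vert W^{1/2}A^{(1)}W^{1/2}\bigr\Vert^2\Bigr)^{1/2}&\lesssim(T\log T)^{1/2}\int\min\{1,|k|/T\}^{3/2}|\hat\phi(k)|\,dk\\
    &\leq T^{1/2-s}(\log T)^{1/2}\norm{\phi}_{\calB^s}.
\end{align*}
Chebyshev's inequality concludes this case, since $1-2s<3-4s$.

\smallskip
\emph{Case (H).} For powers of two $\mu<T$, let $E_\mu=\{\eta:\mu\leq1+\delta(\eta)<2\mu\}$. For the power of two $\mu\in[T,2T)$, let $E_\mu=\{\eta:1+\delta(\eta)\geq\mu\}$. These $O(\log T)$ sets partition $\bR^3$, and $W\asymp T/\mu$ on $E_\mu$. If $Q_\mu$ denotes the Fourier projection onto $E_\mu$, then
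\begin{equation}\label{eq:blocks}
    \bigl\Vert W^{1/2}A^{(1)}W^{1/2}\bigr\Vert\lesssim\sum_{\mu,\nu}\frac{T}{\sqrt{\mu\nu}}\bigl\Vert Q_\mu A^{(1)}Q_\nu\bigr\Vert .
\end{equation}
By the $L^\infty$ bound in \eqref{eq:A-bounds}, the terms with $\mu\nu\geq T^{2-2s+\eps}$ sum to $O(T^{-\eps/2}\log^2T)$, which tends to zero.

For the other terms we use the Hilbert--Schmidt norm:
\[
    \bigl\Vert Q_\mu A^{(1)}Q_\nu\bigr\Vert^2\lesssim\int|\calF A^{(1)}(k)|^2\,\bigl|E_\nu\cap(E_\mu-k)\bigr|\,dk .
\]
By symmetry we may assume that $\nu\leq\mu$. Here $\Sigma$ is a circle of radius $|z|\asymp T$. If $\eta\in E_\nu\cap(E_\mu-k)$, then the points $\eta_0\in\Sigma$ with $|\eta_0-\eta|\leq4\nu$ form an arc of length $\gtrsim\nu$, and each of them satisfies $\delta(\eta_0+k)\leq6\mu$. By Fubini's theorem,
\[
    \bigl|E_\nu\cap(E_\mu-k)\bigr|\lesssim\nu^2\operatorname{length}\{\eta_0\in\Sigma_\zeta:\ \delta_\zeta(\eta_0+k)\leq6\mu\}.
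\]
Now $\delta_\zeta(\eta_0+k)=\delta_{\zeta+i\eta_0}(k)$. If $\eta_0$ is uniform on $\Sigma_\zeta$, then $\zeta+i\eta_0$ has the same law as $\zeta$. So \eqref{eq:prob} gives
\[
    \bE\bigl|E_\nu\cap(E_\mu-k)\bigr|\lesssim\mu^2\nu^2\,T\,|k|^{-2}\log T .
\]
Combining this with \eqref{eq:A-bounds} and \eqref{eq:Fourier}, we find
\begin{align*}
    \bE\bigl\Vert Q_\mu A^{(1)}Q_\nu\bigr\Vert^2&\lesssim\mu^2\nu^2\,T^{-1}\log T\int\min\{1,|k|/T\}^2|\hat\phi(k)|^2dk\\
    &\lesssim\mu^2\nu^2\,T^{-1-2s}\log T .
\end{align*}
Each remaining term of \eqref{eq:blocks} thus has second moment $\lesssim\mu\nu\,T^{1-2s}\log T\leq T^{3-4s+\eps}\log T$. There are $O(\log^2T)$ of them. Chebyshev's inequality finishes the proof, after renaming $\eps$.
\end{proof}

\section{Proofs for Section~\ref{sec:second}}\label{app:second}

\begin{proof}[Proof of Lemma~\ref{lem:expansion}]
Summing \eqref{eq:prob} over dyadic $\mu\leq2T$ gives $\bE\,W(\eta)^2\lesssim(1+T^2/|\eta|^2)\log^2T$. Together with \eqref{eq:A-bounds} and \eqref{eq:Fourier}, this proves the bound on $\bE\,a(\zeta)^2$.

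\smallskip
\emph{The remainder.} Let $\zeta$ be admissible and $k\in\Sigma_\zeta$. Write $\be=\be_\zeta$, $\bff=\be_{\zeta'}e^{-ik\cdot x}$, $a=a(\zeta)$ and $a'=a(\zeta')$. By \eqref{eq:fixed}, \eqref{eq:S} and the symmetry of $A$,
\[
    T^{-2}S_\zeta(k)=\jb{\bff,A\be}-\jb{A\bff,\calG Y}.
\]
Define
\[
    T^{-2}S^{(1)}=\jb{\bff,A^{(1)}\be},\qquad T^{-2}S^{(2)}=\jb{\bff,A^{(2)}\be}-\jb{A^{(1)}\bff,\calG A^{(1)}\be}.
\]
The function $Y'=Y-A^{(1)}\be$ solves
\[
    Y'=Z-A\calG Y',\qquad Z=(A-A^{(1)})\be-A\calG A^{(1)}\be,\qquad\norm{Z}\lesssim T^{-s}a .
\]
By admissibility, $\Vert W^{1/2}Y'\Vert\leq2\Vert W^{1/2}Z\Vert\lesssim T^{1/2-s}a$. It follows that
\[
    \norm{\calG Y'}\lesssim T^{1-s}a,\qquad\norm{\calG Y}\lesssim T^{1-s}a,\qquad\norm{Y'}\leq\norm{Z}+\norm{A\calG Y'}\lesssim T^{1-2s}a .
\]
Since $\Sigma_{\zeta'}=k-\Sigma_\zeta$, we have $W_\zeta(\eta)=W_{\zeta'}(k-\eta)$. By Plancherel's formula, $|\jb{A^{(1)}\bff,\calG Y'}|\lesssim a'\norm{Y'}$. Using also $a,a'\geq T^{-s}$, we obtain
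\begin{align*}
    T^{-2}\bigl|S_\zeta(k)-S^{(1)}-S^{(2)}\bigr|&=\bigl|\jb{\bff,A^{(3)}\be}-\jb{(A-A^{(1)})\bff,\calG Y}-\jb{A^{(1)}\bff,\calG Y'}\bigr|\\
    &\lesssim T^{-3s}+T^{1-3s}a+T^{1-2s}aa'\lesssim T^{1-2s}aa' .
\end{align*}

\smallskip
\emph{Identification of $S^{(1)}+S^{(2)}$.} Fix $\zeta$ and $T$, and consider the conductivity $e^{2\alpha\phi}$ for small real $\alpha$. In the gauge $\alpha g$, its scattering transform is $\alpha S^{(1)}+\alpha^2S^{(2)}+O(\alpha^3)$. For small $\alpha$, the vector $\zeta$ is admissible both in this gauge and in the gauge zero. By Lemma~\ref{lem:invariance}, we may compute the expansion in the gauge zero.

There $h=2\alpha\phi+2\alpha^2\phi^2+O(\alpha^3)$, and the scattering transform equals
\[
    \int h\,\zeta'\cdot(\nabla+\zeta)\psi\;e^{-ik\cdot x}dx,\qquad\text{where }\ \psi=1+\alpha\,G(2\zeta\cdot\nabla\phi)+O(\alpha^2)\ \text{ in }H^1(B_1).
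\]
The Fourier transform of $G(2\zeta\cdot\nabla\phi)$ is $m_\zeta\hat\phi$. From $\zeta'\cdot\zeta'=0$ and $\zeta+\zeta'=-ik$ we get
\[
    2\zeta\cdot\zeta'=-|k|^2,\qquad2\zeta'\cdot(\zeta+i\eta)=p_\zeta(\eta)-|k-\eta|^2 .
\]
Hence $S^{(1)}=-|k|^2\hat\phi(k)$ and
\[
    S^{(2)}=-|k|^2\calF(\phi^2)(k)+\frac1{(2\pi)^d}\int\bigl(2i\zeta\cdot\eta-|k-\eta|^2m_\zeta(\eta)\bigr)\hat\phi(k-\eta)\hat\phi(\eta)\,d\eta .
\]
Symmetrizing under $\eta\mapsto k-\eta$ replaces $2i\zeta\cdot\eta$ by $i\zeta\cdot k=|k|^2/2$. Thus $S^{(1)}+S^{(2)}=H_\zeta[\phi](k)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:comparison}]
Put $K=\lambda^{2-s}+T^{2-2s}$ and $k=te_3$. We first bound $H_\zeta$ on arbitrary events. Fix $O$, and let $E$ be an event for $z$. By \eqref{eq:prob}, the weak-$L^2$ norm of $1/p_\zeta(\eta)$ in $z$ is $\lesssim(|\eta|^2+T|\eta_\perp|)^{-1}$. Since $|2\zeta\cdot\eta|\leq4T|\eta_\perp|$, it follows that
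\begin{equation}\label{eq:m}
    \bE_z\bigl[\mathbf 1_E|m_\zeta(\eta)|\bigr]\lesssim\bP_z(E)^{1/2}\min\{1,T/|\eta|\}.
\end{equation}
Let $\mathcal M$ be the supremum of $|H_\zeta[\phi]|+|\nabla H_\zeta[\phi]|$ over the unit ball about $k$ and over $\phi\in\{\phi_1,\phi_2\}$. By \eqref{eq:H} and \eqref{eq:Fourier},
\[
    \mathcal M\lesssim\lambda^{2-s}+\sum_{\phi\in\{\phi_1,\phi_2\}}\int\jb{k-\eta}^2\phi^*(k-\eta)\,|\hat\phi(\eta)|\,|m_\zeta(\eta)|\,d\eta .
\]
Apply \eqref{eq:m}, and then the Cauchy--Schwarz inequality with \eqref{eq:Fourier}. The region $|\eta|\leq4\lambda$ contributes $O(\lambda^{2-s})$. A shell $|\eta|\asymp N\geq4\lambda$ contributes $O(N^{2-2s}\min\{1,T/N\})$, and these sum to $O(T^{2-2s})$ because $1/2<s<1$. Therefore
\begin{equation}\label{eq:M}
    \bE_z[\mathbf 1_E\mathcal M]\lesssim\bP_z(E)^{1/2}K .
\end{equation}
This also justifies the interchange of integrals that led to \eqref{eq:Hbar}.

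The point $k$ is orthogonal to both $\rho$ and $\xi$, so
\[
    \tilde k=k-\Bigl(1-\sqrt{1-t^2/|z|^2}\Bigr)\xi
\]
belongs to $\Sigma_\zeta$, and $|\tilde k-k|\leq\lambda^2/T\leq1$. The null vector $\zeta'=-\zeta-i\tilde k$ has the same law as $\zeta$, by the symmetry noted after Lemma~\ref{lem:prob}.

Write $\Theta_\zeta=H_\zeta[\phi_1]-H_\zeta[\phi_2]$, and let $a_j$ be the function $a$ of Lemma~\ref{lem:expansion} for $\phi_j$. If $\zeta$ is admissible for both conductivities, then Lemmas~\ref{lem:invariance} and~\ref{lem:expansion} give
\[
    |\Theta_\zeta(\tilde k)|\leq\mathcal R:=CT^{3-2s}\bigl(a_1(\zeta)a_1(\zeta')+a_2(\zeta)a_2(\zeta')\bigr).
\]
By the Cauchy--Schwarz inequality, $\bE\,\mathcal R\lesssim T^{3-4s+\eps}$. Let $E$ be the event that $\mathcal R>1$ or that $\zeta$ fails to be admissible for one of the conductivities. Proposition~\ref{prop:contract} and Markov's inequality give $\bP(E)\lesssim T^{3-4s+\eps}$.

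On $E$ we use $|\Theta_\zeta(k)|\leq2\mathcal M$. Off $E$ we use $|\Theta_\zeta(k)|\leq\min\{1,\mathcal R\}+2\lambda^2T^{-1}\mathcal M$. By \eqref{eq:M},
\[
    |\bE_z\Theta_\zeta(k)|\lesssim\bE_z\min\{1,\mathcal R\}+\bigl(\bP_z(E)^{1/2}+\lambda^2/T\bigr)K .
\]
Squaring and averaging over $O$ gives
\[
    \bE_O|\bE_z\Theta_\zeta(k)|^2\lesssim\bE\,\mathcal R+\bigl(\bP(E)+\lambda^4/T^2\bigr)K^2 .
\]
Since $\lambda^4/T^2\leq T^{-6/5}\leq T^{3-4s}$ and $K\geq1$, the proposition follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:quadratic}]
Let $|k|\leq\lambda$. By symmetry under $\eta\mapsto k-\eta$,
\[
    \tfrac12|k|^2\calF(\phi^2)(k)=(2\pi)^{-d}\int k\cdot(k-\eta)\,\hat\phi(k-\eta)\hat\phi(\eta)\,d\eta .
\]
Thus \eqref{eq:Hbar} can be rewritten as
\[
    \olH_O[\phi](k)-\widehat{\Delta\phi}(k)=-\frac1{(2\pi)^d}\int\bigl(\eta\cdot(k-\eta)+|k-\eta|^2\chi_O(\eta)\bigr)\hat\phi(k-\eta)\hat\phi(\eta)\,d\eta .
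\]
For $|\eta|>4T$ we have $\chi_O(\eta)=1$, and the expression in parentheses equals $k\cdot(k-\eta)$. Decompose the factor $\hat\phi(\eta)$ into the pieces $\hat\phi_N(\eta)$. In the term with index $N$, the other factor may be replaced by $\hat\phi_{\leq M}(k-\eta)$, where $M=4\max\{N,\lambda\}$. This gives
\[
    \olH_O[\phi](k)-\widehat{\Delta\phi}(k)=J_0(k)+\sum_{N\leq8T}I_N(O,k),
\]
where
\begin{align*}
    J_0(k)&=\sum_{N\leq8T}\calF(\nabla\phi_{\leq M}\cdot\nabla\phi_N)(k)+\sum_{N>8T}ik\cdot\calF(\phi_N\nabla\phi_{\leq M})(k),\\
    I_N(O,k)&=\calF(\Delta\phi_{\leq M}\cdot\chi_O\phi_N)(k).
\end{align*}
At $k=te_3$, we set $J=J_0+\sum_{\lambda<N\leq8T}I_N$ and $J'=\sum_{N\leq\lambda}I_N$.

Apply \eqref{eq:LP} with $q=\infty$ to $\phi_{\leq M}$ and with $q=1,2$ to $\phi_N$. Both the $L^\infty$ and the $L^2$ norm of $J_0$ on $B_\lambda$ are
\[
    \lesssim\sum_{N\leq8T}M^{1-s}N^{1-s}+\lambda\sum_{N>8T}N^{1-2s}\lesssim T^{2-2s}.
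\]
Next, the Cauchy--Schwarz inequality gives $|I_N|\lesssim M^{2-s}\norm{\chi_O\phi_N}$. For $N>\lambda$ this is $O(N^{2-2s})$, which proves that $|J|\lesssim T^{2-2s}$.

If $\chi_O(\eta)\neq0$, then $|\eta_\perp|\leq|\eta|^2/(2T)$. This event has probability $\lesssim(|\eta|/T)^2$, so $\bE_O\norm{\chi_O\phi_N}^2\lesssim(N/T)^2N^{-2s}$. Hence
\[
    [J']_\lambda\lesssim\lambda^{d/2}\lambda^{2-s}\sum_{N\leq\lambda}\frac{N^{1-s}}{T}\lesssim\frac{\lambda^{d/2+3-2s}}{T}\leq1 .
\]

Finally, let $d=3$ and $\lambda<N\leq8T$. Then $\chi_O$ depends on $O$ only through $e=e_3\in\mathbb S^2$, and we write $\chi_e$ and $I_N(e,k)$. If $\vartheta$ is the angle between $e$ and $\eta$, then
\[
    \chi_e(\eta)=\chi_0\bigl(T^2|\eta|^{-2}\sin^2\vartheta\bigr),
\]
where $\chi_0$ is a fixed smooth function that equals one near the origin and vanishes on $[1/4,\infty)$. Let $r=N/T\leq8$. For $|\eta|\asymp N$ and $j=0,1,2$, the derivative $\nabla_e^j\chi_e(\eta)$ is $O(r^{-j})$ and vanishes unless $\sin\vartheta\lesssim r$. Therefore
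\[
    \int_{\mathbb S^2}|\nabla_e^j\chi_e(\eta)|^2de\lesssim r^{2-2j}.
\]
The two-dimensional embedding $H^2\subset L^\infty$, rescaled to caps of radius comparable to $r$, gives
\[
    \sup_e|I_N(e,k)|^2\lesssim\sum_{j=0}^2r^{2j-2}\int_{\mathbb S^2}|\nabla_e^jI_N(e,k)|^2de .
\]
Integrate this in $k$, and use Plancherel's formula for each fixed $e$:
\begin{align*}
    [I_N]_\lambda^2\lesssim\int_{B_\lambda}\sup_e|I_N(e,k)|^2dk&\lesssim\norm{\Delta\phi_{\leq M}}_{L^\infty}^2\sum_{j=0}^2r^{2j-2}\int_{\mathbb S^2}\bigl\Vert(\nabla_e^j\chi_e)\hat\phi_N\bigr\Vert^2de\\
    &\lesssim N^{4-2s}\norm{\phi_N}^2\lesssim N^{4-4s}.
\end{align*}
Summing over $N\leq8T$ shows that $[J]_\lambda\lesssim T^{2-2s}$.
\end{proof}

\end{document}
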